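# Quantum Brownian motion from Hamiltonian dynamics at every coupling strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum particle on $\mathbb Z^d$ coupled linearly to one translation-invariant massless Bose field at positive temperature. The particle has no internal degrees of freedom, and its maximal group velocity is below the speed of the bosons. For analytic form factors we prove that it diffuses, with a finite and strictly positive diffusion matrix, in every dimension $d\ge1$, at every temperature, and for every nonzero coupling constant. Repeated position measurements converge to Brownian motion. We also prove return to equilibrium, exponential decay of the velocity autocorrelation, and the Green–Kubo and Einstein relations. The proof establishes a spectral gap for the thermal Liouvillean on a weighted space, without a Markov approximation.

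## 1. Introduction

### 1.1 Previous results

Derivations of diffusion from quantum mechanics are of three kinds.

* **Scaling limits.** The coupling $\lambda$ tends to zero as time grows. Erdős [E] derived the Boltzmann equation for an electron coupled to phonons. Erdős, Salmhofer and Yau [ESY] reached the diffusive scale for a random potential.
* **Environments with short memory.** Diffusion holds for all times in Markovian random potentials [KS], and with an independent reservoir at each site [DFP, DFS].
* **A single propagating field.** De Roeck and Fröhlich [DF] proved diffusion for all times in $d\ge4$. De Roeck and Kupiainen [DK] extended this to fields whose correlations satisfy $\int (1+|t|)^\alpha\sup_x|\zeta(x,t)|\,dt<\infty$ for some $\alpha>1/4$. This covers optical phonons in $d\ge3$ and acoustic phonons in $d\ge4$.

To my knowledge [DK] is the best result of the third kind. Both [DF] and [DK] require small $\lambda$, a mass of order $\lambda^{-2}$, an auxiliary internal degree of freedom, and time-integrable correlations. The introduction of [DK] poses two problems. One is to treat correlations decaying like $t^{-1}$, as for photons or acoustic phonons in $d=3$. The other, called "much more difficult and interesting", is to relax the large mass assumption.

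For a field with linear dispersion, we remove all four requirements. The mass is independent of $\lambda$, and is restricted only by the condition that the particle cannot outrun the field.

### 1.2 The model

Let $X$ be the position operator on $\ell^2(\mathbb Z^d)$, let $1_x$ project onto the site $x$, and let $(E_z\psi)(x)=\psi(x-z)$. The formal Hamiltonian is
$$
\varepsilon(P)+\int_{\mathbb R^d}|q|\,a_q^*a_q\,dq+\lambda\int_{\mathbb R^d}G(|q|)\big(e^{iq\cdot X}a_q+e^{-iq\cdot X}a_q^*\big)\,dq ,
$$
with $G$ real. The field has inverse temperature $\beta\in(0,\infty)$. Write $\mathbb S=S^{d-1}$. We make three assumptions.

**(A1) Hopping.** The dispersion $\varepsilon(k)=\sum_z h_ze^{-ik\cdot z}$ is a finite sum, so that $\varepsilon(P)=\sum h_zE_z$. The coefficients $h_z=h_{-z}$ are real, $h_0=0$, and $\{z:h_z\ne0\}$ generates $\mathbb Z^d$. If $d=1$, the hopping is between nearest neighbours.

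**(A2) Subsonic particle.** $v:=\max_k|\nabla\varepsilon(k)|<1$.

**(A3) Form factor.** For $u>0$ we have $|\mathbb S|\,u^{d-2}G(u)^2=|b(u)|^2$. Here $b$ is analytic in a strip around $\mathbb R$, with $|b(u)|\le Ce^{-\beta|u|}$ there. On the real axis, $b(-u)=\overline{b(u)}$, and $b(u)\neq0$ for large $|u|$.

For $\varepsilon(P)=-\Delta/2m+\text{const}$, (A2) reads $m>\sqrt d$. Assumption (A3) holds at all temperatures for $G(u)=u^{n+1-d/2}e^{-u^2/u_0^2}$, $n=0,1,2,\dots$. In $d=3$, $n=0$ is the Nelson coupling and $n=1$ is the deformation-potential coupling to acoustic phonons. In these examples the field correlations on the light cone decay like $t^{-1}$ in $d=3$, and not at all in $d=1$.

We use the Araki–Woods representation [AW] in the glued form of Jakšić and Pillet [JP1]. Let $\mathfrak h=L^2(\mathbb R\times\mathbb S,dy\,ds)$, with $ds$ normalized, and put $u=-i\partial_y$. A tilde denotes the unitary Fourier transform in $y$. Set
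$$
f_x(y,s)=f(y-s\cdot x,s),\qquad f^t(y,s)=f(y-t,s),\qquad \tilde g(u)=\lambda\, b(u)\sqrt{\frac{u}{1-e^{-\beta u}}}.
$$
A boson is thus a plane front with direction $s$ and position $y$. It moves at speed one and meets the site $x$ when $y\approx s\cdot x$. By (A3) there is $\delta>0$ such that, locally uniformly in $|\operatorname{Im}z|<\beta$,
$$
|(e^{izu}g)(y)|+|(e^{izu}\bar g)(y)|\le Ce^{-\delta|y|}.\tag{1}
$$

Let $\mathcal F$ be the symmetric Fock space over $\mathfrak h$, with vacuum $\Omega_f$ and number operator $N$. Put $H_f=d\Gamma(u)$ and $\varphi(f)=a(f)+a^*(f)$. Let $\Gamma_x$ be the second quantization of $f\mapsto f_x$.

The real space $\mathfrak K=\{f:e^{-\beta u/2}f=\bar f\}$ contains $g$ and is invariant under both kinds of translation. The field algebra $\mathfrak M$ is generated by $e^{i\varphi(f)}$, $f\in\mathfrak K$. It is standard that $\Omega_f$ is cyclic and separating for $\mathfrak M$, that its modular operator is $e^{-\beta H_f}$, and that its modular conjugation is complex conjugation. In particular $e^{i\varphi(\bar f)}\in\mathfrak M'$ for $f\in\mathfrak K$.

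On $\mathcal H=\ell^2(\mathbb Z^d)\otimes\mathcal F$ define
$$
H=\varepsilon(P)+H_f+\varphi(g_X),\qquad \tau_t(B)=e^{itH}Be^{-itH},\qquad X(t)=\tau_t(X).
$$
The group $\tau_t$ preserves $\mathfrak A=\mathcal B(\ell^2)\otimes\mathfrak M$. The two-point function of the coupled field in $\Omega_f$ is $\iint|\tilde g(u)|^2e^{-iu(t-s\cdot x)}du\,ds$, which is the thermal two-point function of the formal model. So this is the usual infinite-volume dynamics, as in [DF, §2.4].

Let $\mathfrak N_0$ be the $*$-algebra spanned by $E_ze^{i\varphi(f_X)}$, with $z\in\mathbb Z^d$ and $f\in\mathfrak K$. Its weak closure $\mathfrak N$ describes the particle's momentum and the field as seen from the particle. It carries a coupled equilibrium state $\omega$, constructed in Lemma 2.

### 1.3 The result

**Theorem 1.** *Assume (A1)–(A3), and let $\lambda\ne0$ be any real number. There are a real positive definite matrix $D$ and a number $\gamma>0$ with the following properties.*

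**(a) Diffusion.** *Start from the product of a finitely supported particle density matrix and the thermal state of the field. Let $\mu_t$ be the distribution of the position at time $t$. As $t\to\infty$,*
$$
\sum_x\mu_t(x)\,x_ix_j=D_{ij}t+O(1),\qquad \sum_x\mu_t(x)e^{ik\cdot x/\sqrt t}\to e^{-k\cdot Dk/2}
$$
*locally uniformly in $k\in\mathbb C^d$. In particular, all rescaled moments converge.*

**(b) Brownian motion.** *Let $\mathbf B$ be Brownian motion with covariance $D$. Let $\Phi\in\mathcal H$ be any unit vector, let $0<t_1<\dots<t_m$, and let $F_1,\dots,F_m$ be Fourier transforms of finite complex measures. Then*
$$
\lim_{n\to\infty}\Big\|F_m\Big(\frac{X(nt_m)}{\sqrt n}\Big)\cdots F_1\Big(\frac{X(nt_1)}{\sqrt n}\Big)\Phi\Big\|^2=\mathbb E\prod_{j}|F_j(\mathbf B_{t_j})|^2 .
$$

**(c) Return to equilibrium.** *For every $B\in\mathfrak N$, $\tau_t(B)\to\omega(B)$ weakly. If $B$ is a trigonometric polynomial in $P$, its expectation in the states of (a) converges at rate $e^{-\gamma t}$.*

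**(d) Green–Kubo and Einstein relations.** *For $e\in\mathbb R^d$ let $\dot X_e=e\cdot\nabla\varepsilon(P)$ and $C_e(t)=\omega(\dot X_e\tau_t(\dot X_e))$. Let $\mathsf v(t,F)$ be the expectation of $\dot X_e$ at time $t$ under $H-Fe\cdot X$, starting from $\omega$. Then*
$$
|C_e(t)|\le Ce^{-\gamma|t|},\qquad e\cdot De=\int_{\mathbb R}C_e(t)\,dt,\qquad \lim_{t\to\infty}\partial_F\mathsf v(t,0)=\frac\beta2\,e\cdot De .
$$

In (b), take $F_j=F(\cdot-\xi_j)$ with $\|F\|_2=1$. The left side is then the joint density of the outcomes $\xi_j$ of successive position measurements with resolution $\sqrt n$. The case $m=1$ gives the central limit theorem for every normal initial state.

The theorem does not treat supersonic particles, and it gives no explicit lower bound on $D$ or $\gamma$. In (d) the force is sent to zero before $t\to\infty$. Internal degrees of freedom and nonlinear boson dispersions, which [DK] allows, are not considered here.

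### 1.4 Strategy

We weight the Hilbert space so that a state loses norm when a boson arrives from far away or escapes for good. The idea comes from Lax–Phillips theory [LP] and from escape functions in hyperbolic dynamics [FS]. Our weight is chosen so that conjugating by it changes the Liouvillean by a bounded operator, for any $\lambda$ (Section 5).

We then show that the states which do not radiate are nearly confined to a compact set (Sections 6 and 7). The difficulty is that the two position arguments of a density matrix can be far apart. We overcome it by scattering two short pulses off the particle. The commutator of the corresponding incoming and outgoing fields reproduces the local hopping operator, as in the $f$-sum rule (Section 3). The same identity excludes conserved quantities (Section 4), which gives both the spectral gap and $D>0$.

Asymptotic fields for a subluminal particle were used at zero temperature in [FGS]. A non-perturbative ergodic theorem for confined classical systems coupled to a field was proved in [JP2].

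## 2. The Liouvillean

For $k\in\mathcal D(u)$, the operator $H_f+\varphi(k)$ has the core $\mathcal D(H_f)\cap\mathcal D(N)$, and
$$
e^{itH_f}e^{-it(H_f+\varphi(k))}=e^{i\vartheta}\exp\Big(-i\varphi\Big(\int_0^tk^{-\sigma}d\sigma\Big)\Big),\qquad|\vartheta|\le t^2\|k\|^2,\tag{2}
$$
with $\vartheta$ real. Each generator in this section is a direct sum of such operators plus a bounded hopping term. It therefore has the same core, and its Dyson series in the hopping converges in norm.

Let $\mathcal T_z=E_z\otimes\Gamma_z$ be the total translation. Put $\Omega_0=\delta_0\otimes\Omega_f$ and
$$
Q'=\sum_zh_z\mathcal T_z+\varphi(\bar g),\qquad L=H-Q',\qquad U(t)=e^{-itL}.
$$

**Lemma 2.** *On $\mathfrak N$ we have $\tau_t(B)=e^{itL}Be^{-itL}$. There is a unit vector $\Omega$, cyclic and separating for $\mathfrak N$, such that $L\Omega=0$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$ is a $\beta$-KMS state for $\tau$. There is also a vector $\Omega^\sharp$ with*
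$$
\langle\Omega_0,B\Omega_0\rangle=\langle\Omega^\sharp,B\Omega\rangle\qquad(B\in\mathfrak N).\tag{3}
$$
*Both $\Omega$ and $\Omega^\sharp$ lie in $\mathcal D(d\Gamma(e^{\eta|y|}))$ for $0<\eta<\delta$.*

*Proof.* The vector $\Omega_0$ is cyclic for $\mathfrak N$. Define $(J\psi)(x)=\Gamma_x\overline{\psi(-x)}$. Then $JE_zJ=\mathcal T_{-z}$ and $J\varphi(f_X)J=\varphi(\bar f)$. Hence $J\mathfrak NJ\subset\mathfrak N'$, and $\Omega_0$ is separating.

On the spanning elements of $\mathfrak N_0$ one has $Je^{-\beta H_f/2}B\Omega_0=B^*\Omega_0$. The space $\mathfrak N_0\Omega_0$ is invariant under $e^{itH_f}$, so it is a core for both sides. Thus $J$ and $e^{-\beta H_f}$ are the modular objects of $(\mathfrak N,\Omega_0)$.

We use the following result of [DJP, §§3, 5]. Let $Q$ be self-adjoint and affiliated with $\mathfrak N$. Suppose that $H_f+Q$ and $H_f+Q-JQJ$ are essentially self-adjoint on the intersections of the domains, and that $\|e^{-\beta Q/2}\Omega_0\|<\infty$. Then the two operators implement the same dynamics on $\mathfrak N$. Moreover, $e^{-\beta(H_f+Q)/2}\Omega_0$ is a $J$-invariant, cyclic and separating KMS vector annihilated by $H_f+Q-JQJ$.

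Take $Q=\varepsilon(P)+\varphi(g_X)$. Then $JQJ=Q'$ and $\|Q^n\Omega_0\|\le C^n\sqrt{n!}$, so the result applies.

Now consider $\Omega(z)=e^{iz(H_f-Q')}\Omega_0$ and its Dyson series in $Q'$. The $n$-th integrand is a sum of at most $C^n$ terms. Each contains at most $n$ field operators, whose arguments are functions from (1) translated by $O(n)$. Hence the $n$-th term has norm at most $C^n/\sqrt{n!}$, also after applying $d\Gamma(e^{\eta|y|})$. So $\Omega(z)$ is analytic for $|\operatorname{Im}z|<\beta$ and lies in the stated domain. By $J$-invariance, $\Omega(-i\beta/2)$ is the KMS vector above, and we normalize it to get $\Omega$.

For real $z$, $e^{iz(H_f-Q')}e^{-izH_f}$ is a unitary in $\mathfrak N'$. Therefore $\langle\Omega(\bar z),B\Omega(z)\rangle=\langle\Omega_0,B\Omega_0\rangle$, first for real $z$ and then by continuation. Taking $z=-i\beta/2$ gives (3). ∎

Set $L_p=L+\varepsilon(P+p)-\varepsilon(P)$. For real $p$ and $B\in\mathfrak N$,
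$$
\tau_t(e^{ip\cdot X}B)=e^{ip\cdot X}B_t,\qquad B_t=e^{itL_p}Be^{-itL}\in\mathfrak N,\qquad B_t\Omega=e^{itL_p}B\Omega .\tag{4}
$$
Indeed, $e^{-ip\cdot X}\tau_t(e^{ip\cdot X})$ and $e^{itL_p}e^{-itL}$ both solve $\dot Y=iY\tau_t(\varepsilon(P+p)-\varepsilon(P))$ with $Y(0)=1$.

### The doubled picture

Let $\hat{\mathcal H}=\ell^2(\mathbb Z^d\times\mathbb Z^d)\otimes\mathcal F$, with sites $Z=(x_1,x_2)$ and $|Z|=\max_j|x_j|$. Put
$$
\hat L=\varepsilon(P_1)-\varepsilon(P_2)+H_f+\varphi(g_{X_1})-\varphi(\bar g_{X_2}),\qquad\hat U(t)=e^{-it\hat L}.
$$
Operators on $\mathcal H$ act on $\hat{\mathcal H}$ through $x_1$ and the field. The terms with index 2 commute with $\mathfrak A$. By Trotter's formula, $\hat U(-t)B\hat U(t)=\tau_t(B)$ for $B\in\mathfrak A$.

Fix $v<v_1<v_2<1$. For small $\mu>0$ and any unit vector $e$, we have $|\operatorname{Im}\varepsilon(k+i\mu e)|\le\mu v_1$. Conjugation by $e^{\mu e\cdot X_j}$ changes only the hopping. This gives the Combes–Thomas bound on the $\mathcal B(\mathcal F)$-valued kernel:
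$$
\|\hat U(t)(Z',Z)\|\le\min\big(1,e^{-\mu(|Z'-Z|-v_1|t|)}\big).\tag{5}
$$
In particular, $\hat U(t)$ acts on bounded $\mathcal F$-valued functions of $Z$.

To $\psi\in\mathcal H$ we associate the translation-invariant function $\hat\psi(x_1,x_2)=\Gamma_{x_2}\psi(x_1-x_2)$. This map takes $E_z$ and $\mathcal T_{-z}$ to the shifts of $x_1$ and $x_2$. It takes the remaining terms of $L$ to those of $\hat L$. By the Dyson series,
$$
\widehat{U(t)\psi}=\hat U(t)\hat\psi.\tag{6}
$$

## 3. Asymptotic fields and short pulses

Fix $r\in\mathbb Z^d$, put $c=(0,r)$, and let $\|\Phi\|_k=\|\langle Z-c\rangle^k\Phi\|$, where $\langle\cdot\rangle=1+|\cdot|$. We identify $\mathcal H$ with the subspace $x_2=r$, so everything in this section applies on $\mathcal H$ too.

For a family of operators, we write $Y=O_{\rm loc}(m)$ if for every $k\ge0$ there are $k'$ and $C$ with $\|Y\Phi\|_k\le Cm\|\Phi\|_{k'}$. We write $Y=o_{\rm loc}(1)$ if such a bound holds with a constant tending to zero. These bounds multiply under composition. Their constants never depend on $r$.

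**Lemma 3.** *Let $B_x$ be either the projection onto $x_2=r+x$, or an operator on $\ell^2(\mathbb Z^d)$, acting on $x_1$, with norm $O(1)$ and matrix supported within a fixed distance of $(x,x)$. For all $k,m\ge0$ there are $k',q,C$ such that*
$$
\|\hat U(-t)B_x\hat U(t)\Phi\|_k\le C\langle x\rangle^{-m}\langle t\rangle^{-m}\big\langle(|t|-|x|)_+\big\rangle^{q}\|\Phi\|_{k'} .
$$

*Proof.* By (5), $\|\hat U(t)\Phi\|_k\le C\langle t\rangle^{k+2d}\|\Phi\|_k$. This suffices if $|x|\le v_2|t|$, because then $\langle x\rangle,\langle t\rangle\le C\langle|t|-|x|\rangle$.

If $|x|>v_2|t|$, split $\Phi$ at $|Z-c|=\frac12(1-v_1/v_2)|x|$. By (5), the inner part reaches the support of $B_x$ with an amplitude exponentially small in $|x|$. The outer part has $k$-norm at most $C\langle x\rangle^{k-k'}\|\Phi\|_{k'}$. Since $|t|\le C|x|$, a large $k'$ gives the claim. ∎

Let $\mathfrak F$ be the space of functions with $\sup_{y,s}\langle y\rangle^q|f(y,s)|<\infty$ for all $q$. For $f\in\mathfrak F$ put
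$$
V_f(x,t)=\langle g_x,f^t\rangle=\iint\overline{\tilde g(u)}\,\tilde f(u,s)\,e^{-iu(t-s\cdot x)}du\,ds,\qquad V_f(t)=\tau_t\big(V_f(X,t)\big).
$$
Then
$$
|V_f(x,t)|\le C_q\int\langle t-s\cdot x\rangle^{-q}ds\le C_q\big\langle(|t|-|x|)_+\big\rangle^{-q}.
$$
By Lemma 3, $V_f(t)$ and $V_f(t)^*$ are $O_{\rm loc}(\langle t\rangle^{-m})$ for every $m$. The constants are controlled by seminorms of $f$.

Differentiation in $t$ gives the pull-through formula
$$
e^{itH}a^*(f^t)e^{-itH}=a^*(f)+i\int_0^tV_f(\sigma)\,d\sigma .\tag{7}
$$
The integral is bounded, so this is an identity of closed operators. Define the outgoing and incoming creation operators
$$
\alpha_\pm(f)=a^*(f)+i\int_0^{\pm\infty}V_f(\sigma)\,d\sigma .
$$
They and their formal adjoints are defined on
$$
\mathcal S_f=\{\Phi:\ \|\Phi\|_k+\|a^*(f)\Phi\|_k<\infty\text{ for all }k\},
$$
which we equip with these seminorms.

The left side of (7) commutes with functions of $X(t)$. Hence, for $f'\in\mathfrak F$,
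$$
[a^*(f'),V_f(t)]=-i\int_0^t[V_{f'}(\sigma),V_f(t)]\,d\sigma=O_{\rm loc}(\langle t\rangle^{-m}),\tag{8}
$$
and likewise for $V_f(t)^*$. Thus $\alpha_\pm(f)-a^*(f)$ and its formal adjoint map $\mathcal S_{f'}$ continuously into itself.

Suppose $\Phi$ has finite support in $Z$ and boundedly many quanta in the span of $f,f'$. Then
$$
[\alpha_+(f),\alpha_-(f')]\Phi=K(f,f')\Phi,\qquad K(f,f'):=\iint_{t'<t}[V_f(t),V_{f'}(t')]\,dt'dt .\tag{9}
$$
Indeed, by (8), the two mixed commutators give the regions $t'<t<0$ and $0<t'<t$. The commutator of the two integrals gives the region $t'<0<t$.

Let $T_x=1_x\varepsilon(P)+\varepsilon(P)1_x$ be the hopping into and out of $x$. Fix a real Schwartz function $\vartheta$ with $\int\vartheta^2=1$ and Fourier support in $1\le|u|\le2$.

**Lemma 4 (short pulses).** *Let $e\in\mathbb S$. For small $\ell>0$ there are $f_\pm^\ell\in\mathfrak F$, supported in $\{\mp s\cdot e\ge\frac12\}$, for which $V_{f^\ell_\pm}(x,t)$ is real and*
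$$
K_\ell:=K(f_+^\ell,f_-^\ell)=-i\int\ell^{-1}\vartheta(t/\ell)^2\,\tau_t(T_0)\,dt+o_{\rm loc}(1)\qquad(\ell\to0).
$$

*Proof.* Let $m_\pm$ be the uniform probability measure on $\{\mp s\cdot e\ge\frac12\}$. Set
$$
\Theta_\pm(x,t)=\ell^{-1/2}\int\vartheta\big((t-s\cdot x)/\ell\big)\,m_\pm(ds).
$$
For small $\ell$, $\tilde g$ has no zeros in $1/\ell\le|u|\le2/\ell$. This is where $\lambda\neq0$ is used. Dividing by $\overline{\tilde g}$, we find $f^\ell_\pm\in\mathfrak F$ with the stated support and $V_{f^\ell_\pm}=\partial_t\Theta_\pm$. Write $V_\pm$ for $V_{f_\pm^\ell}$.

Put $\Theta_\pm(t)=\tau_t(\Theta_\pm(X,t))$ and $j_x=i[\varepsilon(P),1_x]$. Then
$$
V_\pm(t)=\dot\Theta_\pm(t)-J_\pm(t),\qquad J_\pm(t):=\sum_x\Theta_\pm(x,t)\,\tau_t(j_x).
$$
In (9), integrate the total derivatives first in $t'$ and then in $t$. Since $[V_+(t),\Theta_-(t)]=0$, we get
$$
K_\ell=\int[\Theta_+(t),J_-(t)]\,dt+\iint_{t'<t}[J_+(t),J_-(t')]\,dt'dt .\tag{10}
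$$
For $\ell\le1$ and any $q$,
$$
|\Theta_\pm(x,t)|\,\big\langle(|t|-|x|)_+\big\rangle^q\le C_q\ell^{-1/2}\int\big\langle(t-s\cdot x)/\ell\big\rangle^{-2}m_\pm(ds).
$$
By Lemma 3, the local bounds of $J_\pm(t)$ have time integral $O(\ell^{1/2})$. So the double integral in (10) is $O_{\rm loc}(\ell)$.

The single integral in (10) equals
$$
\sum_{x,x'}\int\Theta_+(x,t)\Theta_-(x',t)\,\tau_t([1_x,j_{x'}])\,dt .
$$
Only pairs with $x=x'$ or $h_{x-x'}\ne0$ contribute. Since $[1_0,j_0]=-iT_0$, the pair $(0,0)$ gives the main term. By Lemma 3, any other pair has local bound
$$
C\langle x\rangle^{-d-1}\iint\big\langle(s\cdot x-s'\cdot x')/\ell\big\rangle^{-2}m_+(ds)\,m_-(ds').
$$
For such a pair, $s\cdot x\ne s'\cdot x'$ almost surely. This is clear for $d\ge2$. For $d=1$, equality means $x+x'=0$, which together with $|x-x'|\le1$ forces $x=x'=0$. Dominated convergence completes the proof. ∎

## 4. Absence of conserved quantities

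**Proposition 5.** *Let $p\in\mathbb R^d$, $E\in\mathbb R$, and let $Y\in e^{ip\cdot X}\mathfrak N$ satisfy $\tau_t(Y)=e^{iEt}Y$. Then $Y$ is a scalar, and $Y=0$ unless $p\in(2\pi\mathbb Z)^d$. Moreover, every eigenvector of $L$ is a multiple of $\Omega$.*

*Proof.* **Step 1: $Y$ commutes with the asymptotic fields.** Write $\Phi_t=e^{-itH}\Phi$. If a bounded sequence $Y_n=e^{ip\cdot X}B_n$, with $B_n\in\mathfrak N$, tends strongly to zero, then
$$
\sup_t\|Y_n\Phi_t\|\to0\qquad\text{for all }\Phi\in\mathcal H.\tag{11}
$$
Indeed, the vectors $\Phi=B'\Omega$ with $B'\in\mathfrak N'$ are dense. For these, $\|Y_n\Phi_t\|=\|\tau_t(B_n)B'\Omega\|\le\|B'\|\,\|B_n\Omega\|$.

For $f\in\mathfrak F$, $\Phi,\Phi'\in\mathcal S_f$ and $Y'\in e^{ip\cdot X}\mathfrak N$, put
$$
\Delta_t(Y')=\langle a(f^t)\Phi'_t,Y'\Phi_t\rangle-\langle Y'^*\Phi_t',a^*(f^t)\Phi_t\rangle .
$$
We claim that $\Delta_t(Y')\to0$ as $|t|\to\infty$. For $Y'=e^{ip\cdot X}E_ze^{i\varphi(k_X)}$, the commutation relations give
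$$
|\Delta_t(Y')|\le\|\Phi'\|\,\|\langle k_X,f^t\rangle\Phi_t\|.
$$
This tends to zero by Lemma 3 if $k\in\mathfrak F$, and by density for every $k$.

By Kaplansky's theorem, a general $Y'$ is a bounded strong-$*$ limit of elements of $e^{ip\cdot X}\mathfrak N_0$. By (7), the norms $\|a(f^t)\Phi'_t\|$ and $\|a^*(f^t)\Phi_t\|$ are bounded in $t$. By (11), applied also to the adjoints in $e^{-ip\cdot X}\mathfrak N$, the approximation of $\Delta_t(Y')$ is uniform in $t$. This proves the claim.

For the eigenoperator $Y$, the claim and (7) give
$$
\langle\alpha_\pm(f)^*\Phi',Y\Phi\rangle=\langle Y^*\Phi',\alpha_\pm(f)\Phi\rangle .\tag{12}
$$

**Step 2: $Y$ commutes with every $T_x$.** Let $\Phi,\Phi'$ have finite support and finitely many bosons. By the mapping property following (8), we may apply (12) twice, in either order. Use (9) with the pulses of Lemma 4, for which $K_\ell$ is skew-symmetric. We obtain
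$$
-\langle K_\ell\Phi',Y\Phi\rangle=\langle Y^*\Phi',K_\ell\Phi\rangle.
$$
Letting $\ell\to0$ gives $[Y,T_0]=0$. Since
$$
\mathcal T_xY\mathcal T_{-x}=e^{-ip\cdot x}Y,\tag{13}
$$
it follows that $[Y,T_x]=0$ for all $x$.

**Step 3: the $T_x$ act irreducibly on $\ell^2(\mathbb Z^d)$.** Let $\nu_x=\varepsilon(P)\delta_x/\|h\|_2$. The vectors $e_x^\pm=\delta_x\pm\nu_x$ are eigenvectors of $T_x$ with simple eigenvalues $\pm\|h\|_2$. So a self-adjoint operator commuting with all $T_x$ has $e^\pm_x$ as eigenvectors, with some eigenvalues $c_x^\pm$.

Let $z$ have maximal Euclidean length subject to $h_z\ne0$. Then $\langle e_x^\pm,e_{x+2z}^+\rangle=\pm h_z^2/\|h\|_2^2\neq0$. Therefore $c_x^+=c_x^-=:c_x$, and both $\delta_x$ and $\nu_x$ have eigenvalue $c_x$. It follows that $c_{x+z'}=c_x$ whenever $h_{z'}\ne0$. By (A1) the operator is a scalar.

**Step 4: conclusion.** By Steps 2 and 3, $Y=1\otimes Y_f$ with $Y_f\in\mathfrak M$. By (13), $Y_f\Omega_f$ is an eigenvector of every $\Gamma_x$, or is zero. For $x\ne0$, $\Gamma_{nx}$ converges weakly to the vacuum projection as $n\to\infty$. Hence $Y_f\Omega_f\in\mathbb C\Omega_f$. Since $\Omega_f$ is separating, $Y$ is a scalar. Equation (13) gives the assertion about $p$.

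Finally, let $B\in\mathfrak N$ and let $Y$ be a weak limit point of $T^{-1}\int_0^Te^{-iEt}\tau_t(B)\,dt$ as $T\to\infty$. Then $Y$ is an eigenoperator, and $1_{\{E\}}(L)B\Omega=Y\Omega\in\mathbb C\Omega$. Since $\Omega$ is cyclic, the last assertion follows. ∎

## 5. The escape function

Regard $\mathcal F$ as the $L^2$ space of finite configurations $\Xi$ of points $\xi=(y,s)$. Then
$$
(a^*(f)\psi)(\Xi)=\sum_{\xi\in\Xi}f(\xi)\psi(\Xi\setminus\xi),\qquad\int\sum_{\xi\in\Xi}F(\xi,\Xi\setminus\xi)\,d\Xi=\iint F(\xi,\Xi)\,d\xi\,d\Xi.\tag{14}
$$
For $\eta>0$ and $R\ge1$ define
$$
\rho_\pm(\xi,Z)=\frac{e^{-\eta R}}{e^{\mp\eta(y-s\cdot x_1)}+e^{\mp\eta(y-s\cdot x_2)}},\qquad N_\pm=\sum_{\xi\in\Xi}\rho_\pm(\xi,Z),
$$
$$
A=\log\frac{1+N_+}{1+N_-},\qquad w=\sum_\pm\frac{\eta N_\pm}{1+N_\pm},\qquad\Pi_\pm=1(N_\pm\le1).
$$
The weight $\rho_+$ is large for a boson that has passed both positions by much more than $R$. The weight $\rho_-$ is large for a boson that is still far from reaching either.

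These functions of $(Z,\Xi)$ are translation invariant. They act on $\mathcal H$ by multiplication with $Z=(x,0)$, consistently with the map $\psi\mapsto\hat\psi$. We have
$$
w\ge\tfrac\eta2(1-\Pi_\pm),\qquad\rho_\pm\le e^{-\eta R}e^{\eta|y-s\cdot x_j|}\quad(j=1,2).\tag{15}
$$
In particular, $\mathcal D(e^{|A|})$ contains $\mathcal D(d\Gamma(e^{\eta|y|}))$. For $\eta<\delta$ it therefore contains $E_z\Omega$ and $E_z\Omega^\sharp$ for all $z$.

**Lemma 6.** *Let $\eta<\min(\mu,\delta/4)$ be small enough. There are bounded operators $M_p(\theta)$, analytic in $p\in\mathbb C^d$ and $|\theta|<2$, such that*
$$
\langle\phi,e^{-itL_p}\psi\rangle=\langle e^{\theta A}\phi,\,e^{-it(L+M_p(\theta))}e^{-\theta A}\psi\rangle\tag{16}
$$
*for $\theta=\pm1$, $t\in\mathbb R$ and $\phi,\psi\in\mathcal D(e^{|A|})$. The operator $M=M_0(1)=M_0(-1)^*$ satisfies*
$$
\begin{aligned}
\operatorname{Im}\langle\psi,M\psi\rangle&\le-\tfrac{1-v}2\|w^{1/2}\psi\|^2+Ce^{-\eta R/2}\|\psi\|^2,\\
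\|M\psi\|&\le C\|w^{1/2}\psi\|+Ce^{-\eta R/2}\|\psi\|,
\end{aligned}\tag{17}
$$
*with $C$ independent of $R$.*

*Proof.* For imaginary $\theta$, the unitary $e^{\theta A}$ preserves $\mathcal D(H_f)\cap\mathcal D(N)$. On this core we compute $M_p(\theta)=e^{-\theta A}L_pe^{\theta A}-L$ term by term. Each term will extend to a bounded analytic function on $|\theta|<2$. The conjugation identity, written with $e^{\bar\theta A}\phi$, then continues analytically to $|\operatorname{Re}\theta|\le1$. This gives (16), and also $M_0(\theta)^*=M_0(-\bar\theta)$.

*Free field.* Shifting every $y$ by $t$ multiplies $N_\pm$ by $e^{\pm\eta t}$. So the derivative of $A$ along the free flow is $w$, and $H_f$ contributes $-i\theta w$.

*Hopping.* Treat $Z$ as a continuous variable. Split $\rho_\pm=\rho_{\pm,1}+\rho_{\pm,2}$ in proportion to the two terms of its denominator, and put
$$
w_j=\eta\sum_\pm\frac{\sum_{\xi\in\Xi}\rho_{\pm,j}(\xi,Z)}{1+N_\pm}.
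$$
Direct differentiation gives
$$
w_1+w_2=w\le2\eta,\qquad|\nabla_{x_j}A|\le w_j,\qquad|\nabla_Z^2A|\le C\eta w,\qquad|\nabla_Zw_j|\le C\eta w_j,
$$
with $C$ independent of $\eta$ and $R$.

Let $E^{(j)}_z$ be the shift of $x_j$. Conjugation multiplies it by $e^{\theta(A(Z')-A(Z))}$, where $Z'$ is $Z$ with $x_j$ replaced by $x_j-z$. This factor is bounded. For $\theta=1$ it equals $1-z\cdot\nabla_{x_j}A+O(\eta w)$.

The last derivative bound gives $\|[w_j^{1/2},E_z^{(j)}]\psi\|\le C\eta\|w_j^{1/2}\psi\|$, and likewise for $w$. Since $\sum_zh_z\,z\,E_z^{(j)}=i\nabla\varepsilon(P_j)$, the first-order term obeys
$$
|\langle\psi,\nabla_{x_j}A\cdot\nabla\varepsilon(P_j)\psi\rangle|\le\|w_j^{1/2}\psi\|\,\|w_j^{1/2}\nabla\varepsilon(P_j)\psi\|\le(v+C\eta)\|w_j^{1/2}\psi\|^2 .
$$
Summing over $j$, the hopping part $M_{\rm hop}$ of $M$ satisfies
$$
|\langle\psi,M_{\rm hop}\psi\rangle|\le(v+C\eta)\|w^{1/2}\psi\|^2,\qquad\|M_{\rm hop}\psi\|\le C\|w^{1/2}\psi\|.
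$$
We fix $\eta$ so that $C\eta\le(1-v)/2$ in the first bound.

*Interaction.* Conjugating $a^*(g_{X_1})$ and subtracting it inserts into (14) the factor
$$
\kappa_\xi=e^{-\theta(A(\Xi)-A(\Xi\setminus\xi))}-1.
$$
Let $\rho=\rho_+(\xi)+\rho_-(\xi)$ and $\pi_\xi=\sum_\pm\rho_\pm(\xi)/(1+N_\pm(\Xi))$. Then $\pi_\xi\le\rho$ and, whatever the number of bosons, $\sum_{\xi\in\Xi}\pi_\xi\le2$. Also
$$
|A(\Xi)-A(\Xi\setminus\xi)|\le\min\big(\log(1+\rho),\ \pi_\xi(1+\rho)\big).
$$
Hence $|\kappa_\xi|\le2\pi_\xi(1+\rho)^3$. The Cauchy–Schwarz inequality with weights $\pi_\xi$ gives
$$
\Big|\sum_{\xi}g_{x_1}(\xi)\kappa_\xi\psi(\Xi\setminus\xi)\Big|^2\le8\sum_\xi|g_{x_1}(\xi)|^2\rho(1+\rho)^6|\psi(\Xi\setminus\xi)|^2 .
$$
By (14), (15) and (1), this operator has norm at most $Ce^{-\eta R/2}$. The annihilation term is its adjoint with $\theta$ replaced by $-\bar\theta$. The terms with $\bar g_{X_2}$ are treated in the same way.

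Adding the three contributions proves (17). ∎

From now on $\eta$ is fixed. Note that $\lambda$ enters (17) only through the constants multiplying $e^{-\eta R/2}$.

## 6. States far from the diagonal radiate

**Proposition 7.** *Let $R\to\infty$ along a sequence, and let $t=t_R\in[R^2-1,R^2]$. Suppose that unit vectors $\psi=\psi_R\in\mathcal H$ satisfy*
$$
\|(1-\Pi_+)U(t)\psi\|+\|(1-\Pi_-)U(-t)\psi\|\to0 .
$$
*Then $\|1(|X|>R)\psi\|\to0$.*

*Proof.* Suppose instead that $\|1(|X|>R)\psi\|$ stays bounded below along a subsequence. Put $\zeta^\pm=\Pi_\pm U(\pm t)\psi$ and $\psi^\pm=U(\mp t)\zeta^\pm$. Then $\|\psi^\pm-\psi\|\le\epsilon_R$ for some positive $\epsilon_R\to0$.

**Step 1: choice of a centre.** For $\phi\in\mathcal H$, let $\|\hat\phi\|_{-d-1}$ be the weighted norm centred at $c=(0,r)$. The sum over $r$ of its square equals $C\|\phi\|^2$. Hence
$$
\|\hat\psi\|_{-d-1}^2+\sum_\pm\|\hat\zeta^\pm\|_{-d-1}^2+\epsilon_R^{-2}\sum_\pm\|\hat\psi^\pm-\hat\psi\|^2_{-d-1}
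$$
has bounded sum over $r$. On the other hand, $\sum_{|r|>R}\|\hat\psi(0,r)\|^2$ is bounded below. So for some $r$ with $|r|>R$ and $\hat\psi(0,r)\neq0$, the displayed quantity is at most $C\|\hat\psi(0,r)\|^2$.

Fix this $r$ and divide all the vectors by $\|\hat\psi(c)\|$. Then $\chi:=\hat\psi(c)$ is a unit vector of $\mathcal F$, and
$$
\|\hat\psi\|_{-d-1}+\|\hat\zeta^\pm\|_{-d-1}\le C,\qquad\|\hat\psi^\pm-\hat\psi\|_{-d-1}\to0 .\tag{18}
$$
In particular, $\chi^\pm:=\hat\psi^\pm(c)$ satisfies $\|\chi^\pm-\chi\|\to0$. Passing to a subsequence, we may assume $r/|r|\to e$. Below, pairings are sums over $Z$, estimated by $|\langle\Phi,\hat\psi\rangle|\le\|\Phi\|_{d+1}\|\hat\psi\|_{-d-1}$.

**Step 2: half of the asymptotic modes are empty.** Call $f$ *$\pm$-admissible* if $|f(y,s)|\le C_0e^{-\delta|y|}$ and $f=0$ where $\pm s\cdot r>0$. It may depend on $R$, but $C_0$ may not. Such a front moves away from both $0$ and $r$ as time tends to $\pm\infty$.

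The analogue of (7) on $\hat{\mathcal H}$ is
$$
\hat U(-t)a^*(f^t)\hat U(t)=a^*(f)+I_t,\qquad I_t=i\int_0^t\big(V_f(\sigma)-V'_f(\sigma)\big)d\sigma,
$$
where $V_f'(\sigma)=\hat U(-\sigma)\langle\bar g_{X_2},f^\sigma\rangle\hat U(\sigma)$.

Let $f$ be $+$-admissible. On its support, $\sigma-s\cdot(r+x)\ge\sigma-|x|$. Thus $|\langle\bar g_{r+x},f^\sigma\rangle|\le C_q\langle(\sigma-|x|)_+\rangle^{-q}$ for $\sigma\ge0$. Lemma 3 gives $I_t=O_{\rm loc}(1)$.

On the same directions, $\rho_+^{-1}\le2e^{\eta(R-y+|Z-c|)}$. Recall the standard bound $\|a(k)\phi\|\le\|\rho^{-1/2}k\|\,\|d\Gamma(\rho)^{1/2}\phi\|$. Since $N_+\le1$ on $\zeta^+$, it gives
$$
\|a(f^t)\hat\zeta^+(Z)\|\le Ce^{\eta(R-t+|Z-c|)/2}\|\hat\zeta^+(Z)\| .
$$
Let $\Phi\in\mathcal D(a^*(f))$ be supported in $|Z-c|\le R$. By (5),
$$
\|e^{\eta|Z-c|/2}\hat U(t)\Phi\|_{d+1}\le Ct^Ce^{\eta(R+v_1t)/2}\|\Phi\|.
$$
Combining these bounds with (6) and (18), we get
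$$
|\langle(a^*(f)+I_t)\Phi,\hat\psi^+\rangle|=|\langle\hat U(t)\Phi,a(f^t)\hat\zeta^+\rangle|\le Ct^Ce^{\eta R-\eta(1-v_1)t/2}\|\Phi\|=o(1)\|\Phi\|.\tag{19}
$$
The same holds for $-$-admissible $f$, with $I_{-t}$ and $\hat\psi^-$.

We draw two consequences. First, take $\Phi$ supported at $c$. Then (19) shows that $\phi\mapsto\langle a^*(f)\phi,\chi^\pm\rangle$ is uniformly bounded. That is,
$$
\|a(f)\chi^\pm\|\le C(C_0)\qquad\text{for $\pm$-admissible } f.\tag{20}
$$

Second, let $f_\pm$ be fixed bounded functions, with compact support in $y$ and support in $\{\mp s\cdot e\ge\frac12\}$. For large $R$ they are $\pm$-admissible, with $\mp s\cdot r\ge|r|/3$ on their support. For fixed $x$ and $\sigma$, it follows that $\langle\bar g_{r+x},f_\pm^\sigma\rangle\to0$. By Lemma 3 and dominated convergence, the $V'$ part of $I_{\pm t}$ is $o_{\rm loc}(1)$. So $a^*(f_\pm)+I_{\pm t}=\alpha_\pm(f_\pm)+o_{\rm loc}(1)$.

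If a family $\Phi_R$ is bounded in $\mathcal S_{f_\pm}$, its part in $|Z-c|>R$ tends to zero in $\mathcal S_{f_\pm}$. Hence (18) and (19) give
$$
\langle\alpha_\pm(f_\pm)\Phi_R,\hat\psi\rangle\to0\qquad\text{for every such family.}\tag{21}
$$

**Step 3: the local field does not freeze the hopping.** Fix $z$ with $h_z\ne0$, and let $\Phi_0=\delta_{(z,r)}\otimes\chi$.

For $x\in\{0,z\}$ and $0<|\sigma|\le1$, put $k=\sigma^{-1}\int_0^\sigma(g_x)^{-\sigma'}d\sigma'$. Split $k=k_++k_-$ according to the sign of $s\cdot r$, so that $k_\pm$ is $\pm$-admissible with a uniform $C_0$. The two parts are orthogonal. By (20),
$$
\|(e^{-i\sigma\varphi(k)}-1)\chi\|\le\sum_\pm\big(|\sigma|\,\|\varphi(k_\pm)\chi^\pm\|+2\|\chi-\chi^\pm\|\big)\le C|\sigma|+o(1).
$$
Let $W_\sigma=e^{i\sigma H_f}e^{-i\sigma H}$. By (2) and Duhamel's formula for the hopping, $\|(W_\sigma-1)\delta_x\otimes\chi\|\le C|\sigma|+o(1)$. Since $\tau_\sigma(T_0)=W_\sigma^*T_0W_\sigma$ and $T_0\delta_z=h_z\delta_0$, we obtain
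$$
\|\tau_\sigma(T_0)\Phi_0-h_z\,\delta_c\otimes\chi\|\le C|\sigma|+o(1).
$$
This difference is bounded in $\|\cdot\|_{2d+2}$, and $\|\Phi\|_{d+1}^2\le\|\Phi\|\,\|\Phi\|_{2d+2}$. Therefore
$$
|\langle\tau_\sigma(T_0)\Phi_0,\hat\psi\rangle-h_z|\le C|\sigma|^{1/2}+o(1),
$$
uniformly in $|\sigma|\le1$. For $|\sigma|>1$, the pairing is bounded by a fixed polynomial in $\sigma$.

By Lemma 4, we can now fix $\ell$ so small that $|\langle K_\ell\Phi_0,\hat\psi\rangle|\ge|h_z|/2$ for all large $R$.

**Step 4: contradiction.** Truncating $f^\ell_\pm$ to $|y|\le n$ changes $K_\ell$ by $o_{\rm loc}(1)$ as $n\to\infty$. Fix truncations $f_\pm$ such that $K=K(f_+,f_-)$ satisfies $|\langle K\Phi_0,\hat\psi\rangle|\ge|h_z|/3$ for large $R$.

The modes $f_+$ and $f_-$ are orthogonal. Let $\Phi$ be the projection of $\Phi_0$ onto states with at most $n'$ quanta in each of them. By (20), $\|\Phi-\Phi_0\|\le C/\sqrt{n'}+o(1)$. So for a fixed large $n'$,
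$$
|\langle K\Phi,\hat\psi\rangle|\ge|h_z|/4\qquad\text{for all large }R.
$$
By (8), the families $\alpha_\mp(f_\mp)\Phi$ are bounded in $\mathcal S_{f_\pm}$. Then (9) and (21) give
$$
\langle K\Phi,\hat\psi\rangle=\langle\alpha_+(f_+)\alpha_-(f_-)\Phi,\hat\psi\rangle-\langle\alpha_-(f_-)\alpha_+(f_+)\Phi,\hat\psi\rangle\to0 .
$$
This is a contradiction. ∎

## 7. The spectral gap

**Lemma 8.** *For $t\in[R^2-1,R^2]$, the distance from $\Pi_+U(t)1(|X|\le R)U(t)\Pi_-$ to the compact operators tends to zero as $R\to\infty$.*

*Proof.* By (6), each factor $U(t)$ is a sum over the displacement of $Z$ in the kernel of $\hat U(t)$. By (5), the terms with displacement greater than $v_2t$ have total norm tending to zero. We discard them.

Finitely many blocks remain. Up to field translations they have the form
$$
\Pi_+(Z'')\,\hat U(t)(Z'',Z')\,\hat U(t)(Z',Z)\,\Pi_-(Z),\qquad|Z|,|Z''|\le R+v_2t .
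$$
By (2) and the Dyson series, the product of the two kernels is a norm-convergent sum of integrals of scalar multiples of $e^{i\varphi(k)}e^{-2itH_f}$.

On the range of $\Pi_+(Z'')$, every boson has $\rho_+\le1$. Hence $y\le2R+v_2t+C<t$ for large $R$. Similarly, on the range of $\Pi_-(Z)$ every boson has $y>-t$. After applying $e^{-2itH_f}$, it has $y>t$.

So each integrand contains the factor $\Gamma(1_{y<t})e^{i\varphi(k)}\Gamma(1_{y>t})$. Under $\mathcal F=\mathcal F_{y<t}\otimes\mathcal F_{y>t}$, this factor equals
$$
\big(e^{i\varphi(k1_{y<t})}|\Omega_f\rangle\langle\Omega_f|\big)\otimes\big(|\Omega_f\rangle\langle\Omega_f|e^{i\varphi(k1_{y>t})}\big).
$$
It has rank one and is norm-continuous in $k$. Each block is therefore compact. ∎

**Theorem 9.** *There are $R$ and $\gamma,p_0>0$ with the following property. For $p\in\mathbb C^d$ with $|p|<p_0$, and $t\ge0$, the operator $e^{itL_p}$ preserves $\mathcal D(e^A)$, and*
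$$
e^{A}e^{itL_p}e^{-A}=e^{t\Lambda(p)}\mathcal P_p+O(e^{-\gamma t})
$$
*in operator norm, uniformly in $p$. The function $\Lambda$ and the rank-one projections $\mathcal P_p$ are analytic, with $\Lambda(0)=0$ and $\mathcal P_0=|e^A\Omega\rangle\langle e^{-A}\Omega|$.*

*Proof.* Let $S(t)=e^{-it(L+M)}$, $T=2R^2$ and $\epsilon=e^{-\eta R/2}$.

**Step 1: the essential norm of $S(T)$ is less than one for large $R$.** Suppose this fails along a sequence $R\to\infty$. For each such $R$ there are unit vectors $\zeta_j\to0$ weakly with $\liminf_j\|S(T)\zeta_j\|\ge1$.

We have $\frac d{dt}\|S(t)\zeta\|^2=2\operatorname{Im}\langle S(t)\zeta,MS(t)\zeta\rangle$. The first bound in (17) therefore gives $\|S(t)\|\le2$ on $[0,T]$, and
$$
\limsup_j\int_0^T\|w^{1/2}S(t)\zeta_j\|^2dt\le CT\epsilon .
$$
By Duhamel's formula and the second bound in (17),
$$
\limsup_j\sup_{t\le T}\|(S(t)-U(t))\zeta_j\|\le CT\epsilon^{1/2}.
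$$
With (15), this yields
$$
\limsup_j\int_0^1\Big(\|(1-\Pi_-)U(\sigma)\zeta_j\|^2+\|(1-\Pi_+)U(T-\sigma)\zeta_j\|^2\Big)d\sigma\le CT^3\epsilon .
$$
By Fatou's lemma, there are $\sigma\in[0,1]$ and a subsequence of $j$ along which the integrand is $O(T^3\epsilon)$.

Put $t=R^2-\sigma$ and $\psi_j=U(R^2)\zeta_j$. Then $\|(1-\Pi_\pm)U(\pm t)\psi_j\|^2=O(T^3\epsilon)$, which tends to zero with $R\to\infty$. Consequently,
$$
\|1(|X|\le R)\psi_j\|^2=\big\langle U(t)\psi_j,\ \Pi_+U(t)1(|X|\le R)U(t)\Pi_-\ U(-t)\psi_j\big\rangle+o(1),
$$
with an error uniform in $j$. For fixed $R$, the $\psi_j$ tend weakly to zero. By Lemma 8, we can choose $j=j(R)$ so that $\|1(|X|\le R)\psi_j\|\to0$. By Proposition 7, also $\|1(|X|>R)\psi_j\|\to0$. This is impossible for unit vectors.

**Step 2: the leading eigenvalue.** Fix $R$ as in Step 1. The spectrum of $S(T)$ in $|z|\ge1$ consists of finitely many isolated eigenvalues of finite multiplicity. Let $\mathcal P$ be their Riesz projection. Then $S(nT)(1-\mathcal P)$ decays exponentially.

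Let $\phi,\psi\in\mathcal D(e^{|A|})$. By Proposition 5 and Wiener's theorem, $\langle\phi,U(nT)\psi\rangle-\langle\phi,\Omega\rangle\langle\Omega,\psi\rangle$ tends to zero in Cesàro mean square. By (16), so does
$$
\langle e^A\phi,S(nT)\mathcal Pe^{-A}\psi\rangle-\langle\phi,\Omega\rangle\langle\Omega,\psi\rangle .
$$
This sequence is a finite linear combination of terms $n^kz^n$ with $|z|\ge1$. It must therefore vanish identically.

By density, $S(T)\mathcal P=\mathcal P=|e^{-A}\Omega\rangle\langle e^A\Omega|$. So $1$ is a simple eigenvalue of $S(T)$, and the rest of the spectrum lies in a smaller disc. Also $S(t)e^{-A}\Omega=e^{-A}\Omega$ for all $t$, by (16).

**Step 3: perturbation in $p$.** Let $S^\sharp_p(t)=e^{it(L+M_p(-1))}$. The space $\mathcal D(e^{|A|})$ is a core for $e^{\pm A}$. So (16) gives $e^{itL_p}=e^{-A}S^\sharp_p(t)e^A$ on $\mathcal D(e^A)$.

The operator $S^\sharp_p(T)$ is analytic in $p$, and $S^\sharp_0(T)=S(T)^*$. For small $p$ it has a simple eigenvalue near $1$, with an analytic projection $\mathcal P_p$. Its powers decay exponentially on the complementary subspace, uniformly in $p$. The group $S_p^\sharp(t)$ commutes with $\mathcal P_p$, so it acts on the range of $\mathcal P_p$ as $e^{t\Lambda(p)}$. Here $\Lambda$ is analytic and $\Lambda(0)=0$. Writing $t=nT+\sigma$ with $0\le\sigma<T$ finishes the proof. ∎

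## 8. Proof of Theorem 1

Theorem 9 gives, for $\phi,\psi\in\mathcal D(e^{|A|})$,
$$
\langle\phi,e^{itL_p}\psi\rangle=e^{t\Lambda(p)}c_{\phi,\psi}(p)+O(e^{-\gamma t}),\qquad c_{\phi,\psi}(0)=\langle\phi,\Omega\rangle\langle\Omega,\psi\rangle .\tag{22}
$$
All terms are analytic in $p$, so (22) may be differentiated at $p=0$.

**Part (a).** We have $\delta_x\otimes\Omega_f=\mathcal T_x\Omega_0=E_x\Omega_0$, and $\mathcal T_x\in\mathfrak N'$. By (3), for $B\in\mathfrak N$,
$$
\langle\delta_x\otimes\Omega_f,\,B\,\delta_{x'}\otimes\Omega_f\rangle=\langle E_{x-x'}\Omega^\sharp,B\Omega\rangle .\tag{23}
$$
Let $\varrho$ be the initial density matrix. By (4), (23) and (22),
$$
\sum_x\mu_t(x)e^{ip\cdot x}=\sum_{x,x'}\varrho(x',x)e^{ip\cdot x}\langle E_{x-x'}\Omega^\sharp,e^{itL_p}\Omega\rangle=e^{t\Lambda(p)}c(p)+O(e^{-\gamma t}),\tag{24}
$$
with $c$ analytic and $c(0)=1$. By (5), $\mu_t$ has exponential tails, so (24) holds for small complex $p$.

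The Hamiltonian $H$ is invariant under $(x,s)\mapsto(-x,-s)$. For the initial state $\Omega_0$, the mean of $\mu_t$ is thus zero, which forces $\nabla\Lambda(0)=0$. Put $D=-\nabla^2\Lambda(0)$. Differentiating (24) twice gives the second moments, and shows that $D$ is real and nonnegative. Setting $p=k/\sqrt t$ gives the Gaussian limit.

It remains to prove $D>0$. Suppose $e\cdot De=0$ for some $e\neq0$. In the state $\Omega_0$, the second moment of $e\cdot X(t)$ is then bounded. So for a small nonzero $p$ parallel to $e$,
$$
\operatorname{Re}\langle\Omega_0,\tau_t(e^{ip\cdot X})\Omega_0\rangle\ge\tfrac12\qquad\text{for all }t\ge0.
$$
Any weak limit point of $T^{-1}\int_0^T\tau_t(e^{ip\cdot X})\,dt$ is therefore nonzero. It is $\tau$-invariant, and by (4) it lies in $e^{ip\cdot X}\mathfrak N$. This contradicts Proposition 5.

**Part (b).** Let $e_j(k)=e^{ik\cdot X(nt_j)/\sqrt n}$. By dominated convergence, it suffices to show that
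$$
Y_1:=e_1(k_1)\cdots e_m(k_m)\,e_m(k_m')\cdots e_1(k_1')\ \longrightarrow\ \kappa:=\mathbb E\,e^{i\sum_j(k_j+k_j')\cdot\mathbf B_{t_j}}
$$
weakly. Put $s_j=t_j-t_{j-1}$ with $t_0=0$, and set
$$
l_j=\sum_{i\ge j}(k_i+k_i'),\qquad p_j=l_j/\sqrt n,\qquad q_j=k'_j/\sqrt n.
$$
The operator $Y_1$ is given by the recursion
$$
Y_{m+1}=1,\qquad Y_j=\tau_{ns_j}\big(e^{ik_j\cdot X/\sqrt n}\,Y_{j+1}\,e^{iq_j\cdot X}\big).
$$
By (4), $Y_j=e^{ip_j\cdot X}B_j$ with $B_j\in\mathfrak N$ unitary, and
$$
B_j\Omega=e^{ins_jL_{p_j}}e^{-iq_j\cdot X}B_{j+1}e^{iq_j\cdot X}\Omega .
$$
All factors are unitary, and $e^{iq_j\cdot X}\Omega\to\Omega$. Hence, in $\mathcal H$,
$$
B_1\Omega=\big(e^{ins_1L_{p_1}}e^{-iq_1\cdot X}\big)\cdots\big(e^{ins_mL_{p_m}}e^{-iq_m\cdot X}\big)\Omega+o(1).
$$
The operator $X$ commutes with $A$. By Theorem 9, the $j$-th factor, conjugated by $e^A$, converges strongly to $e^{-s_jl_j\cdot Dl_j/2}\mathcal P_0$. The product of these scalars is $\kappa$. So $B_1\Omega\to\kappa\Omega$ weakly.

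Since $\mathfrak N'\Omega$ is dense, $B_1\to\kappa$ weakly. Finally $e^{-ip_1\cdot X}\to1$ strongly, so $Y_1\to\kappa$ weakly.

**Part (c).** By (22) at $p=0$, $e^{itL}\to|\Omega\rangle\langle\Omega|$ weakly. Thus $\tau_t(B)\Omega\to\omega(B)\Omega$ weakly. Since $\mathfrak N'\Omega$ is dense, $\tau_t(B)\to\omega(B)$ weakly. If $B$ is a trigonometric polynomial in $P$, then $B\Omega\in\mathcal D(e^{|A|})$. The exponential rate follows from (23) and (22).

**Part (d).** Put $W=(e\cdot\nabla)^2\varepsilon(P)$. We differentiate $\langle\Omega,e^{itL_{\kappa e}}\Omega\rangle$ at $\kappa=0$ by Duhamel's formula and compare with (22).

The first derivative gives $it\,\omega(\dot X_e)=O(1)$. So $\omega(\dot X_e)=0$, and $C_e(t)=\langle\dot X_e\Omega,e^{itL}\dot X_e\Omega\rangle$ decays exponentially by (22). The second derivative gives
$$
it\,\omega(W)-2\int_0^t(t-\sigma)C_e(\sigma)\,d\sigma=-t\,e\cdot De+O(1).
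$$
Since $C_e(-t)=\overline{C_e(t)}$, the real and imaginary parts yield
$$
e\cdot De=\int_{\mathbb R}C_e(\sigma)\,d\sigma,\qquad\omega(W)=2\int_0^\infty\operatorname{Im}C_e(\sigma)\,d\sigma .
$$

The gauge transformation $e^{iFt\,e\cdot X}$ removes the force and replaces $P$ by $P+Fte$. Therefore
$$
\begin{aligned}
\partial_F\mathsf v(t,0)&=t\,\omega(W)+i\int_0^t\sigma\,\omega\big([\tau_\sigma(\dot X_e),\tau_t(\dot X_e)]\big)\,d\sigma\\
&=t\,\omega(W)-2\int_0^t(t-\sigma)\operatorname{Im}C_e(\sigma)\,d\sigma\ \longrightarrow\ 2\int_0^\infty\sigma\operatorname{Im}C_e(\sigma)\,d\sigma .
\end{aligned}
$$
The limit equals $\mathcal C'(0)$, where $\mathcal C(E)=\int e^{-i\sigma E}C_e(\sigma)\,d\sigma$. The KMS condition reads $\mathcal C(-E)=e^{-\beta E}\mathcal C(E)$. Differentiating at $E=0$ gives $\mathcal C'(0)=\frac\beta2\mathcal C(0)=\frac\beta2\,e\cdot De$. ∎
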